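\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[authoryear]{natbib}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Commutators of $C^1$ germs tangent to the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the group of germs of $C^1$ diffeomorphisms of $(\R^n,0)$ that are tangent to the identity is perfect, for every $n\geq1$. It therefore has no nontrivial homomorphism to $\R$, although by Thurston's stability theorem each of its nontrivial finitely generated subgroups has one. More precisely, (a) every such germ is a product of a bounded number of commutators, and (b) their entries can be taken tangent to the identity at the square root of the rate of the given germ, which is optimal. The origin may be replaced by any compact set. We deduce that the abelianization of $\Diff^1_+([0,1])$ is $\R^2$, and that the identity component of the compactly supported $C^1$ diffeomorphism group of a manifold with boundary is perfect in dimension at least two. On the half-line, we show that perfectness is lost as soon as a modulus of continuity is imposed on the derivative.
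\end{abstract}

\section{Introduction}
Does a germ of $C^1$ diffeomorphism have an additive invariant that is not determined by its derivative at the fixed point? The stability theorem of \cite{thurston74a} suggests that it might. It says that every nontrivial finitely generated group of $C^1$ germs tangent to the identity has a nontrivial homomorphism to $\R$. The homomorphism is obtained by dividing displacements by the largest displacement of a generator, so it depends on the subgroup. To our knowledge it has remained open, even in dimension one, whether the whole group of such germs has a nontrivial homomorphism to $\R$. See the problem list of \cite{navas18}, where the possibility of an unexpected homomorphism is compared with the one that \cite{mather85} found for derivatives of bounded variation.

We show that there is none, in any dimension: the group is perfect, and a bounded number of commutators suffices. Hence every homomorphism from the group of all $C^1$ germs to an abelian group factors through the Jacobian at the fixed point.

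The two classical ways of producing commutators do not give this. The first linearizes a contraction \citep{sternberg57}, and $C^1$ contractions need not be $C^1$ linearizable. The second, due to \cite{mather74,mather75}, conjugates by a homothety that is far from the identity. If one cuts a germ into pieces supported in annuli and does this on every annulus, the conjugating maps do not fit together into a $C^1$ germ. Our main observation is that a commutator with one large entry and one entry of size $\varepsilon$ can be rewritten as a commutator whose entries both have size $O(\sqrt\varepsilon)$.

The paper has three parts.

\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item We first write every $C^1$-small diffeomorphism of a ball as a product of four commutators with $C^1$-small entries. The estimate is scale invariant, so it can be applied on all the balls of a Whitney cover at once. This gives Theorem \ref{thm:main}, which answers the question above, and from which we derive a dichotomy for normal subgroups. The closest earlier results on germs concern the smooth category. \cite{sergeraert77} proved perfectness for $C^\infty$ germs of the half-line that are infinitely tangent to the identity, and \cite{fukui80} computed the first homology of smooth diffeomorphism groups fixing a point.\footnote{Without a fixed point, the identity component of the compactly supported $C^r$ group of an $n$-manifold is perfect for $r=\infty$ \citep{thurston74b} and for finite $r\neq n+1$ \citep{mather74,mather75}. \cite{tsuboi89} treats the higher homology in class $C^1$. Factorizations whose entries are close to the identity are known in class $C^\infty$; see \cite*{hrt13} and \cite{em25}. We do not use these results to prove Theorem \ref{thm:main}.}

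\item We then impose a modulus of continuity on the derivative. On the half-line, the group of germs tangent to the identity is then never perfect. We also determine exactly for which moduli the group of all germs has a homomorphism to $\R$ that does not factor through the derivative.

\item Finally, in Section \ref{sec:boundary}, we compute the abelianization of the $C^1$ diffeomorphism group of the closed interval, and we prove the $C^1$ counterpart of the theorem of \cite{rybicki98} on smooth diffeomorphisms of manifolds with boundary.
\end{enumerate}

\section{Setting}\label{sec:setting}
Let $G_n$ be the group of germs at $0$ of $C^1$ diffeomorphisms of $\R^n$ that fix $0$, and let
\[
P_n:=\{f\in G_n: Df(0)=I\}.
\]
Products are compositions. The \defn{commutator} with \defn{entries} $g$ and $h$ is $[g,h]:=ghg^{-1}h^{-1}$. A group is \defn{perfect} if it is generated by commutators. Homomorphisms are not assumed to be continuous.

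The \defn{size} of a compactly supported $C^1$ map $f:\R^n\to\R^n$, that is, of one equal to the identity outside a compact set, is
\[
\|f\|:=\sup_x|Df(x)-I|,
\]
where $|\cdot|$ is the operator norm. If $\|f\|<1$ then $f$ is a diffeomorphism, and the chain rule gives
\begin{equation}\label{eq:size}
1+\|fg\|\leq(1+\|f\|)(1+\|g\|),\qquad \|f^{-1}\|\leq\frac{\|f\|}{1-\|f\|}.
\end{equation}

Let $K\subseteq\R^n$ be closed and non-empty, and let $d(x)$ be the distance from $x$ to $K$. A map $f$ is \defn{tangent to the identity along $K$} if $f(x)=x$ and $Df(x)=I$ for all $x\in K$. Let $P(K)$ be the group of compactly supported $C^1$ diffeomorphisms of $\R^n$ with this property. The \defn{rate} of $f\in P(K)$ is
\[
\mu_f(t):=\sup\{|Df(x)-I|: d(x)\leq t\}.
\]
By uniform continuity, $\mu_f(t)\to0$ as $t\to0$. Integrating along the segment from $x$ to a nearest point of $K$ gives
\begin{equation}\label{eq:disp}
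|f(x)-x|\leq d(x)\,\mu_f(d(x)).
\end{equation}

\begin{remark}\label{rem:cutoff}
Let $\chi_\delta$ be a smooth function with values in $[0,1]$ that equals $1$ near $K$, vanishes where $d\geq\delta$, and has gradient $O(1/\delta)$. By \eqref{eq:disp}, the map $\id+\chi_\delta\,(f-\id)$ has size $O(\mu_f(\delta))$, and it agrees with $f$ near $K$. If $K$ is compact, this only requires $f$ to be defined near $K$. Thus a germ tangent to the identity along a compact set $K$ has representatives in $P(K)$ of arbitrarily small size.
\end{remark}

\subsection{Discussion of the setting}
Conjugation by a similarity does not change the size. This property of class $C^1$ lets us shrink a diffeomorphism at no cost. It also means that shrinking gains nothing: infinitely many rescaled copies of a fixed nontrivial diffeomorphism, placed on disjoint balls that converge to a point, never form a $C^1$ map. Every diffeomorphism that enters an infinite construction must therefore be small, including those that only serve to move the others.

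\section{Main results}\label{sec:results}

\paragraph{Notation} Balls are closed unless stated otherwise, and $cB$ is the ball with the same center as $B$ and $c$ times its radius. In the proofs of Proposition \ref{prop:ball} and Theorem \ref{thm:main}, $C$ denotes a constant that depends only on $n$ and may change from line to line. All proofs are in the appendix.

\subsection{Support in a ball}\label{sec:ball}

\begin{proposition}\label{prop:ball}
There are $\varepsilon_0>0$ and $C_0$, depending only on $n$, with the following property. If a $C^1$ diffeomorphism $f$ of $\R^n$ is supported in a ball $B$ and $\|f\|\leq\varepsilon_0$, then $f$ is a product of four commutators whose entries are $C^1$ diffeomorphisms supported in $2B$, each of size at most $C_0\|f\|^{1/2}$.
\end{proposition}
\noindent That $f$ is a product of commutators is due to \cite{mather75}. What we need is the bound on the entries.

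\subsection{Tangency along a closed set}\label{sec:closed}

\begin{theorem}\label{thm:main}
For each $n\geq1$ there are $\varepsilon_1>0$, $C_1$ and an integer $N$ such that the following holds for every non-empty closed set $K\subseteq\R^n$.
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item Every $f\in P(K)$ with $\|f\|\leq\varepsilon_1$ is a product of $N$ commutators whose entries $h$ lie in $P(K)$ and satisfy
\[
\mu_h(t)\leq C_1\,\mu_f(2t)^{1/2}\quad\text{for all }t>0.
\]
\item If $K$ is compact, every element of the group of $C^1$ germs tangent to the identity along $K$ is a product of $N$ commutators in that group. In particular, $P_n$ is perfect and has no nontrivial homomorphism to $\R$.
\item The commutator subgroup of $G_n$ is $\{f:\det Df(0)=1\}$.
\end{enumerate}
\end{theorem}

The idea of the proof is as follows. A small diffeomorphism of a ball is the product of two diffeomorphisms of about half its size. We conjugate them into two disjoint smaller balls, where their sizes no longer add up, and we repeat. Each step costs two commutators, which we rewrite so that their entries are small. The steps take place in regions that shrink to a point, and this allows all the even steps, and all the odd steps, to be performed simultaneously.\footnote{Several ingredients are classical. Reducing a $C^1$ norm by subdividing and separating the pieces goes back to \cite{mather75} and \cite{tsuboi89}, and infinite repetition to \cite{anderson58}. Grouping a telescoping product into even and odd terms parallels the argument of \cite{fack82} for $C^*$-algebras. The identity in Lemma \ref{lem:slow} says that a perturbation of a map can be pushed along its orbits without changing the conjugacy class, which is the principle behind the rolling-up construction of \cite{mather74}. We apply it to a high root of the conjugating map.}

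\subsubsection{Rates and normal subgroups}
The square root in Theorem \ref{thm:main} (i) cannot be improved, because of the following bound.

\begin{proposition}\label{prop:sharp}
Suppose $f\in P_n$ is a product of commutators with entries $h_1,\dots,h_k\in P_n$, and let $\eta(t):=\max_j\mu_{h_j}(t)$, the rates being taken with $K=\{0\}$. Then
\[
|f(x)-x|=O\big(|x|\,\eta(2|x|)^2\big)\quad\text{as }x\to0.
\]
\end{proposition}

Although perfect, $P_n$ is not simple. For each $s>0$, the germs with $f(x)-x=O(|x|^{1+s})$ form a nontrivial proper subgroup of $P_n$ that is normal in $G_n$. The normal subgroups of $G_n$ that do not lie in $P_n$, on the other hand, all come from $\GL_n(\R)$.

\begin{proposition}\label{prop:normal}
Every normal subgroup of $G_n$ either is contained in $P_n$ or contains $P_n$.
\end{proposition}

\subsubsection{Examples}

\paragraph{Example A.} Let $f(x)=x+|x|^sx$ with $s>0$, so that $\mu_f(t)$ has order $t^s$. Theorem \ref{thm:main} gives entries with rate $O(t^{s/2})$. By Proposition \ref{prop:sharp}, entries with rate $o(t^{s/2})$ never suffice, whatever the number of commutators.

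\paragraph{Example B.} Let $n=1$ and $g(x)=\frac x2\big(1+1/\log(1/|x|)\big)$. This is a $C^1$ germ with $g'(0)=1/2$. For small $x\neq0$,
\[
\frac{2^kg^k(x)}{x}=\prod_{i=0}^{k-1}\left(1+\frac1{\log(1/|g^i(x)|)}\right)
\]
tends to infinity, because $\log(1/|g^i(x)|)$ grows at most linearly in $i$. So $g$ is not $C^1$ conjugate to $x/2$. By Theorem \ref{thm:main} (iii), no homomorphism from $G_1$ to an abelian group distinguishes the two germs.

\subsection{Changing the regularity}\label{sec:moduli}
A \defn{modulus} is a continuous, concave, strictly increasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. Let $G^\omega$ be the group of germs at $0$ of $C^1$ diffeomorphisms $f$ of $[0,\infty)$ for which $|f'(x)-f'(y)|/\omega(|x-y|)$ is bounded for $x\neq y$ near $0$. Let $P^\omega$ be the subgroup defined by $f'(0)=1$. Every finitely generated group of $C^1$ germs of the half-line lies in some $G^\omega$.

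\begin{proposition}\label{prop:moduli}
Let $\omega$ be a modulus.
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item $P^\omega$ has a nontrivial homomorphism to $\R$.
\item The commutator subgroup of $G^\omega$ equals $P^\omega$ if and only if
\begin{equation}\label{eq:dini}
\int_0^x\omega(t)\,\frac{dt}t=O(\omega(x))\quad\text{as }x\to0.
\end{equation}
If \eqref{eq:dini} fails, some homomorphism $G^\omega\to\R$ is nonzero on $P^\omega$.
\end{enumerate}
\end{proposition}
\noindent Part (i) is Thurston's argument with a fixed normalization, and the sufficiency of \eqref{eq:dini} is the usual linearization argument. The homomorphism in part (ii) averages the logarithms of the factors of a product like the one in Example B.

H\"older moduli satisfy \eqref{eq:dini}. A modulus equal to $(\log(1/t))^{-\beta}$ near $0$ does not, for any $\beta>0$. By Theorem \ref{thm:main} (i) with $K=(-\infty,0]$, none of the homomorphisms of Proposition \ref{prop:moduli} extends to the corresponding group of all $C^1$ germs.

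\section{Manifolds with boundary}\label{sec:boundary}
For a smooth manifold $M$ with boundary, let $\Diff^1_c(M)_0$ be the group of $C^1$ diffeomorphisms joined to the identity by a compactly supported isotopy that is continuous in the $C^1$ topology. Boundary points are allowed to move.

\begin{theorem}\label{thm:boundary}\
\begin{enumerate}[leftmargin=0.8cm,label=(\roman*)]
\item The map $f\mapsto(\log f'(0),\log f'(1))$ identifies the abelianization of $\Diff^1_+([0,1])$ with $\R^2$. Every element of its kernel is a product of $N+2$ commutators in that kernel.
\item If $\dim M\geq2$, then $\Diff^1_c(M)_0$ is perfect.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) has a translation into foliations. A diffeomorphism $f\in\Diff^1_+([0,1])$ is the boundary holonomy of a transversely oriented $C^1$ foliated interval bundle over a compact orientable surface with connected boundary if and only if $f'(0)=f'(1)=1$. A single surface serves for all such $f$.
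\end{remark}

\section{Discussion}
Theorem \ref{thm:main} shows that the homomorphisms supplied by Thurston's theorem do not survive enlargement of the group: every finitely generated subgroup of $P_n$ lies in the commutator subgroup of a larger one. It also says how much tangency has to be given up in the process.

We have not determined the least possible $N$, and we do not know whether every element of $P_n$ is a single commutator. Our argument concerns the first homology only, and it leaves open whether $P_n$ is acyclic.

\appendix
\section{Appendix}

\subsection{Proofs for Section \ref{sec:ball}}
We use three lemmas. The first assembles diffeomorphisms with disjoint supports, the second balances the entries of a commutator, and the third is the step that we iterate.

\begin{lemma}\label{lem:glue}
Let $U_1,U_2,\dots$ be pairwise disjoint open subsets of a bounded set. Let $g_i$ be a $C^1$ diffeomorphism with compact support in $U_i$, with $\|g_i\|\leq1/2$ and $\|g_i\|\to0$. Then
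\[
\bigoplus_ig_i:=\id+\sum_i(g_i-\id)
\]
is a compactly supported $C^1$ diffeomorphism of size $\sup_i\|g_i\|$. It equals $g_i$ on $U_i$, and it is tangent to the identity along the complement of $\bigcup_iU_i$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:glue}]
The supports are disjoint, so the derivative of $\sum_{i=k}^l(g_i-\id)$ is bounded by $\sup_{i\geq k}\|g_i\|$. All terms vanish outside one bounded set. Hence the series converges in the $C^1$ norm and can be differentiated term by term. The resulting map has size at most $1/2$, so it is a diffeomorphism.
\end{proof}
\noindent Finite families are included. Since $g_i$ preserves $U_i$, a word in several such maps, all built on the same sets $U_i$, can be evaluated on each $U_i$ separately.

Next, suppose that $a$ is a $C^1$ diffeomorphism supported in a fixed bounded set, and that $\varphi$ is a smooth compactly supported diffeomorphism. At the point $\varphi(x)$,
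\[
D(\varphi a\varphi^{-1})-I=\Big(D\varphi(a(x))\,\big(Da(x)-I\big)+D\varphi(a(x))-D\varphi(x)\Big)D\varphi(x)^{-1}.
\]
Since $|a(x)-x|$ is at most a constant times $\|a\|$, we get
\begin{equation}\label{eq:conj}
\|\varphi a\varphi^{-1}\|\leq c\,\|a\|,
\end{equation}
where $c$ depends only on the bounded set and on bounds for $D\varphi$, $D^2\varphi$ and $(D\varphi)^{-1}$.

\begin{lemma}\label{lem:slow}
Let $U\subset\R^n$ be open and bounded, and let $\alpha$ be the time-one map of a smooth vector field $X$ with compact support in $U$. There is a constant $c=c(X,U)$ such that, if $a$ is a $C^1$ diffeomorphism with compact support in $U$ and $\|a\|\leq\varepsilon$, where $0<\varepsilon\leq1$, then
\[
[a,\alpha]=[h,g]
\]
for $C^1$ diffeomorphisms $h,g$ with compact support in $U$ and size at most $c\sqrt\varepsilon$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:slow}]
Let $\varphi^t$ be the flow of $X$. Put
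\[
m:=\lceil\varepsilon^{-1/2}\rceil,\qquad\gamma:=\varphi^{1/m},\qquad a_i:=\gamma^ia\gamma^{-i}\quad(0\leq i\leq m),
\]
so that $a_0=a$ and $a_m=\alpha a\alpha^{-1}$. Define
\[
h:=a_0a_1\cdots a_{m-1},\qquad g:=a_m\gamma.
\]
Both have compact support in $U$. Since $\gamma h\gamma^{-1}=a_1\cdots a_m$, we have
\[
hg=a_0\,(a_1\cdots a_m)\,\gamma=a\gamma h.
\]
Therefore $[h,g]=a\gamma\,g^{-1}=a\,a_m^{-1}=[a,\alpha]$.

For $0\leq t\leq1$, the maps $\varphi^t$ satisfy \eqref{eq:conj} with a common constant $c'$, which we enlarge so that $\|\varphi^t\|\leq c't$. By \eqref{eq:size},
\[
1+\|h\|\leq(1+c'\varepsilon)^m\leq e^{2c'\sqrt\varepsilon},\qquad 1+\|g\|\leq(1+c'\varepsilon)(1+c'\sqrt\varepsilon).\qedhere
\]
\end{proof}

We now fix some geometry. Let $B_0$ be the unit ball, let $p:=(2,0,\dots,0)$, and let $\sigma(x):=p+(x-p)/4$. The function $\ell(x):=2-x_1$ satisfies $\ell\circ\sigma=\ell/4$. Put
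\[
U_0:=\{x:|x|<2,\ 1/5<\ell(x)<16/5\},\qquad B_j:=\sigma^j(B_0),\qquad U_j:=\sigma^j(U_0).
\]
The set $U_j$ is open and convex, contains $B_j\cup B_{j+1}$, and lies in $2B_0$. Since $\ell(B_j)=4^{-j}[1,3]$, the balls $B_j$ are pairwise disjoint. Since $\ell(U_j)\subseteq4^{-j}(1/5,16/5)$, we have $U_j\cap U_k=\emptyset$ whenever $|j-k|\geq2$.

Choose disjoint balls $B^+,B^-\subset B_1$, and let $S_\pm$ be the homothety of positive ratio that maps $B_0$ onto $B^\pm$. It is the time-one map of an affine vector field, whose trajectory from $x\in B_0$ during times $[0,1]$ is the segment from $x$ to $S_\pm(x)$. These segments lie in the convex hull of $B_0\cup B_1$, a compact subset of $U_0$. Cutting off the field, we obtain a smooth vector field with compact support in $U_0$ whose time-one map $\alpha_\pm$ equals $S_\pm$ on $B_0$.

\begin{lemma}\label{lem:step}
Let $f$ be supported in $B_j$ with $\|f\|\leq\varepsilon$, where $0<\varepsilon\leq1/2$. There is a $C^1$ diffeomorphism $\tilde f$ supported in $B_{j+1}$, with $\|\tilde f\|\leq2\varepsilon/3$, such that $f\tilde f^{-1}$ is a product of two commutators whose entries have compact support in $U_j$ and size at most $C\sqrt\varepsilon$.
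\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:step}]
Conjugation by $\sigma^j$ preserves sizes, so we may take $j=0$. Let $b:=(\id+f)/2$ and $a:=fb^{-1}$. Then $f=ab$, both factors are supported in $B_0$, and $\|b\|\leq\varepsilon/2$. Moreover
\[
Da(b(x))-I=\big(Df(x)-Db(x)\big)Db(x)^{-1},
\]
so $\|a\|\leq(\varepsilon/2)/(1-\varepsilon/2)\leq2\varepsilon/3$. Put
\[
\tilde f:=(\alpha_+a\alpha_+^{-1})(\alpha_-b\alpha_-^{-1}).
\]
The two factors equal $S_+aS_+^{-1}$ and $S_-bS_-^{-1}$. They have the sizes of $a$ and $b$, and they are supported in the disjoint balls $B^+$ and $B^-$. Hence $\|\tilde f\|\leq2\varepsilon/3$. Finally,
\[
f\tilde f^{-1}=\big(a\,[b,\alpha_-]\,a^{-1}\big)\,[a,\alpha_+].
\]
Rewrite both commutators by Lemma \ref{lem:slow}. The first factor becomes $a[h,g]a^{-1}=[aha^{-1},aga^{-1}]$, and these entries have size at most $C\sqrt\varepsilon$ by \eqref{eq:size}.
\end{proof}

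\begin{proof}[Proof of Proposition \ref{prop:ball}]
After conjugating by a similarity we may assume that $B=B_0$. We may also assume that $\varepsilon:=\|f\|$ is positive. Starting from $f_0:=f$, Lemma \ref{lem:step} produces diffeomorphisms $f_j$ supported in $B_j$, with $\|f_j\|\leq(2/3)^j\varepsilon$, such that
\[
f_jf_{j+1}^{-1}=[h_{j,1},h_{j,2}]\,[h_{j,3},h_{j,4}].
\]
Each $h_{j,k}$ has compact support in $U_j$ and size at most $C(2/3)^{j/2}\sqrt\varepsilon$. If $\varepsilon_0$ is small enough, Lemma \ref{lem:glue} defines
\[
u_k:=\bigoplus_{j\text{ even}}h_{j,k},\qquad v_k:=\bigoplus_{j\text{ odd}}h_{j,k}\qquad(1\leq k\leq4).
\]
These are $C^1$ diffeomorphisms supported in $2B_0$, of size at most $C\sqrt\varepsilon$.

The map $[u_1,u_2][u_3,u_4]$ equals $f_j$ on $B_j$ for even $j$, equals $f_j^{-1}$ on $B_j$ for odd $j$, and is the identity elsewhere. The map $[v_1,v_2][v_3,v_4]$ equals $f_j$ on $B_j$ for odd $j$, equals $f_j^{-1}$ on $B_j$ for even $j\geq2$, and is the identity elsewhere. Therefore
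\[
f=[u_1,u_2][u_3,u_4][v_1,v_2][v_3,v_4].\qedhere
\]
\end{proof}

\subsection{Proofs for Section \ref{sec:closed}}
We recall the Whitney cover in the form that we need. Let $\Omega:=\R^n\setminus K$.

\begin{lemma}\label{lem:whitney}
There are countably many balls $Q_i$, with centers $x_i\in\Omega$ and radii $r_i=d(x_i)/10$, such that:
\begin{enumerate}[leftmargin=0.8cm,label=(\alph*)]
\item the balls $\frac1{10}Q_i$ are pairwise disjoint;
\item the indices split into classes $J_1,\dots,J_L$, with $L$ depending only on $n$, such that the balls $5Q_i$ in each class are pairwise disjoint;
\item there is a smooth partition of unity $(\chi_i)$ on $\Omega$, with $\chi_i$ supported in $Q_i$ and $|\nabla\chi_i|\leq C/r_i$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:whitney}]
Take a maximal family satisfying (a). For $x\in\Omega$, the ball with center $x$ and radius $d(x)/100$ meets some $\frac1{10}Q_i$. As $d$ is $1$-Lipschitz, this gives $d(x)\leq\frac{101}{99}d(x_i)$ and then $x\in\frac12Q_i$. If $5Q_i$ meets $5Q_j$, then $1/3\leq r_i/r_j\leq3$. By (a) and a comparison of volumes, each $5Q_i$ meets at most $C$ of the others, and a greedy coloring gives (b). For (c), take non-negative bump functions that equal $1$ on $\frac12Q_i$, are supported in $Q_i$ and have gradient at most $C/r_i$, and divide them by their sum.
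\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) We keep only the indices $i$ for which $Q_i$ meets the support of $f$. On $Q_i$ we have $9r_i\leq d\leq11r_i$. So the remaining radii are bounded, and the corresponding balls $5Q_i$ lie in a bounded set. By Lemma \ref{lem:whitney} (a), only finitely many of these radii exceed any given positive number.

Let $w_i:=\chi_i\,(f-\id)$. By \eqref{eq:disp} and Lemma \ref{lem:whitney} (c),
\begin{equation}\label{eq:w}
\sup|Dw_i|\leq C\mu_f(11r_i)\leq C\varepsilon_1.
\end{equation}
For $0\leq k\leq L$ put
\[
F_k:=\id+\sum_{i\in J_1\cup\dots\cup J_k}w_i,
\]
so that $F_0=\id$ and $F_L=f$. If $\varepsilon_1$ is small enough, then Lemma \ref{lem:glue}, applied to each class, shows that $F_k$ is $C^1$ with $\|F_k\|\leq1/2$. We may also assume that $\varepsilon_1\leq1/11$. Then $|F_k(x)-x|\leq|f(x)-x|\leq r_i$ on $Q_i$, and so $F_k(Q_i)\subseteq2Q_i$.

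For $i\in J_k$ define $g_i:=\id+w_i\circ F_{k-1}^{-1}$. This map is supported in $2Q_i$, and $\|g_i\|\leq C\mu_f(11r_i)$ by \eqref{eq:w}. Furthermore,
\begin{equation}\label{eq:frag}
F_kF_{k-1}^{-1}=\id+(F_k-F_{k-1})\circ F_{k-1}^{-1}=\bigoplus_{i\in J_k}g_i.
\end{equation}
After decreasing $\varepsilon_1$ once more, Proposition \ref{prop:ball} writes each $g_i$ as a product of four commutators whose entries are supported in $4Q_i$ and have size at most $C\mu_f(11r_i)^{1/2}\leq1/2$. These sizes tend to zero with $r_i$, and the interiors of the balls $5Q_i$, $i\in J_k$, are disjoint subsets of $\Omega$. By Lemma \ref{lem:glue}, corresponding entries can be assembled over $i\in J_k$ into elements of $P(K)$. Thus \eqref{eq:frag} is a product of four commutators in $P(K)$, and
\[
f=(F_LF_{L-1}^{-1})\cdots(F_1F_0^{-1})
\]
is a product of $N:=4L$ commutators.

Let $h$ be one of the entries. If $Dh(x)\neq I$, then $x\in4Q_i$ for some $i$ in the relevant class. In that case $d(x)\geq6r_i$, and
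\[
|Dh(x)-I|\leq C\mu_f(11r_i)^{1/2}\leq C\mu_f(2d(x))^{1/2}.
\]
This proves the bound on $\mu_h$.

(ii) By Remark \ref{rem:cutoff}, the germ has a representative to which part (i) applies. For $P_n$, take $K=\{0\}$.

(iii) Every commutator has Jacobian $1$ at the origin. Conversely, suppose that $A:=Df(0)$ lies in $\SL_n(\R)$, which is the commutator subgroup of $\GL_n(\R)$. Then $f=(fA^{-1})A$ with $fA^{-1}\in P_n$, and part (ii) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $g=\id+u$ and $h=\id+v$ be the entries of one of the commutators. For a point $z$ near $0$, put $y:=(hg)^{-1}(z)$. Then
\[
[g,h](z)-z=gh(y)-hg(y)=\big(u(y+v(y))-u(y)\big)-\big(v(y+u(y))-v(y)\big).
\]
Apply this at the successive points $z$ that occur when the product of commutators is evaluated at $x$. Each point in the display is then $x+o(|x|)$, so for small $x$ it lies in the ball of radius $2|x|$ about $0$. On that ball $u$ and $v$ are $\eta(2|x|)$-Lipschitz, and they vanish at $0$. Hence each commutator moves its point by at most $4|x|\,\eta(2|x|)^2$.
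\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Let $\Gamma$ be a normal subgroup containing a germ $g$ with $A:=Dg(0)\neq I$. Choose $v$ with $Av\neq v$, and then $\lambda\in(0,1)$ such that $Av\neq\lambda^jv$ for all $j\in\Z$. The vectors $v$ and $Av$ have distinct images in the compact manifold $Y:=(\R^n\setminus\{0\})/\lambda^\Z$. Let $B$ be an open ball centered at $v$, and put $W:=\bigcup_{j\in\Z}\lambda^jB$. If $B$ is small, the images of $W$ and $AW$ in $Y$ have disjoint closures. Since $g(x)=Ax+o(|x|)$, the sets $W$ and $g(W)$ are disjoint near $0$.

Let $P_W$ be the group of germs at $0$ of elements of $P(\R^n\setminus W)$. Cutting off near $0$ as in Remark \ref{rem:cutoff} gives small representatives that still lie in $P(\R^n\setminus W)$. So $P_W$ is perfect by Theorem \ref{thm:main} (i). For $a,b\in P_W$, the germ $gag^{-1}$ commutes with $a$ and $b$, and therefore $[a,b]=[[a,g],b]\in\Gamma$. Hence $P_W\subseteq\Gamma$.

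Put $W':=\bigcup_j\lambda^j(\frac12B)$. By compactness of $Y$, there are $A_1,\dots,A_q\in\GL_n(\R)$ such that the sets $A_kW'$ cover $\R^n\setminus\{0\}$. Lift a smooth subordinate partition of unity $(\theta_k)$ from $Y$, so that $|\nabla\theta_k(x)|=O(1/|x|)$. For $f\in P_n$, the germs
\[
F_k:=\id+(\theta_1+\dots+\theta_k)(f-\id)
\]
lie in $P_n$ by \eqref{eq:disp}. The germ $F_kF_{k-1}^{-1}$ is the identity outside $F_{k-1}(A_kW')$. Since $F_{k-1}(x)=x+o(|x|)$, near $0$ this set lies in $A_k\bigcup_j\lambda^j(\frac34B)$. Thus $F_kF_{k-1}^{-1}\in A_kP_WA_k^{-1}\subseteq\Gamma$ for each $k$, and $f=F_q\in\Gamma$.
\end{proof}

\subsection{Proofs for Section \ref{sec:moduli}}
\begin{proof}[Proof of Proposition \ref{prop:moduli}]
Here constants may depend on the germs involved. By concavity, $\omega$ is subadditive and $\omega(ct)\leq c\,\omega(t)$ for $c\geq1$. The germ $f_\omega(x):=x+\int_0^x\omega(t)\,dt$ therefore belongs to $P^\omega$. Fix a non-principal ultrafilter $\mathcal U$ on the positive integers.

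(i) Choose positive numbers $x_k\to0$, and for $f\in P^\omega$ put
\[
\psi(f):=\lim_{\mathcal U}\frac{f(x_k)-x_k}{x_k\,\omega(x_k)}.
\]
The quotients are bounded by \eqref{eq:disp}. If $f=\id+u$ and $g=\id+v$, then $fg-\id=u+v+(u\circ g-u)$, and the last term is $O(x\,\omega(x)^2)$. So $\psi$ is a homomorphism. By concavity, $\psi(f_\omega)\geq1/2$.

(ii) Suppose that \eqref{eq:dini} holds. Let $f\in P^\omega$, let $S(x):=x/2$, and put $g:=Sf$. We work on an interval $[0,\delta]$ on which $0<g'\leq2/3$ and $\log f'$ has modulus of continuity $O(\omega)$. For $x,y$ in this interval and $t:=|x-y|$,
\begin{align*}
\sum_{k\geq0}\big|\log f'(g^k(x))-\log f'(g^k(y))\big|
&\leq c\sum_{k\geq0}\omega\big((2/3)^kt\big)\\
&\leq c\,\omega(t)+\frac c{\log(3/2)}\int_0^t\omega(s)\,\frac{ds}s=O(\omega(t)).
\end{align*}
Taking $y=0$ shows that $\prod_{k\geq0}f'(g^k(x))$ converges uniformly to a positive function. Its primitive $h$ with $h(0)=0$ lies in $P^\omega$, by the same estimate. We have $(hg)'=h'/2$, so $hg=Sh$, that is, $f=[S^{-1},h^{-1}]$. As $G^\omega/P^\omega$ is abelian, the commutator subgroup is $P^\omega$.

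Now suppose that \eqref{eq:dini} fails. Then there are $0<a_k<b_k\to0$ with
\[
I_k:=\int_{a_k}^{b_k}\omega(t)\,\frac{dt}t\geq k\,\omega(b_k).
\]
For $f\in G^\omega$ put $u_f:=\log f'-\log f'(0)$. Then $u_f=O(\omega)$ and $u_{fg}=u_f\circ g+u_g$. Define
\[
\Psi(f):=\lim_{\mathcal U}\frac1{I_k}\int_{a_k}^{b_k}u_f(x)\,\frac{dx}x.
\]
A change of variables gives
\[
\int_{a_k}^{b_k}u_f(g(x))\,\frac{dx}x=\int_{g(a_k)}^{g(b_k)}u_f(y)\,\kappa(y)\,\frac{dy}y,\qquad\kappa(y):=\frac{y\,(g^{-1})'(y)}{g^{-1}(y)}.
\]
The numbers $\log(g(a_k)/a_k)$ and $\log(g(b_k)/b_k)$ are bounded. Replacing the limits on the right by $a_k$ and $b_k$ therefore changes the integral by $O(\omega(b_k))=o(I_k)$. Since $\kappa(y)\to1$ as $y\to0$, replacing $\kappa$ by $1$ changes it by a further $o(I_k)$. Hence $\Psi(fg)=\Psi(f)+\Psi(g)$. Finally, $u_{f_\omega}=\log(1+\omega)$ gives $\Psi(f_\omega)=1$.
\end{proof}

\subsection{Proofs for Section \ref{sec:boundary}}
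\begin{proof}[Proof of Theorem \ref{thm:boundary}]
(i) The map is a surjective homomorphism. Extending by the identity identifies its kernel with $P(K)$, where $K=\R\setminus(0,1)$. Let $f\in P(K)$. By Remark \ref{rem:cutoff}, there is $f_1\in P(K)$ with $\|f_1\|\leq\varepsilon_1$ that agrees with $f$ near $K$. By Theorem \ref{thm:main}, $f_1$ is a product of $N$ commutators in $P(K)$. The map $f_1^{-1}f$ has compact support in $(0,1)$. Every compactly supported $C^1$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms \citep{tsuboi08}, which gives the claim.

(ii) Put $m:=\dim M-1\geq1$ and $\HH:=\R^m\times[0,\infty)$, with coordinates $(x,y)$. The group is generated by diffeomorphisms $f$ that are supported in the unit ball of a chart $\R^{m+1}$ or $\HH$ and have size as small as we please. This is the usual fragmentation: cut an isotopy into short steps and, in each of finitely many charts in turn, divide the current map $F$ by $\id+\theta\,(F-\id)$ for a cutoff function $\theta$. Proposition \ref{prop:ball} deals with interior charts, so we work in $\HH$.

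Call a map constructed from $f$ \emph{small} if it is supported in a fixed bounded set and its size tends to $0$ with $\|f\|$. Once its size is less than $1$, a small map of $\HH$ to itself that preserves $\partial\HH$ is a diffeomorphism, and the linear isotopy shows that it lies in $\Diff^1_c(\HH)_0$. Products and inverses of small maps are small. So is the commutator of a small map with a fixed smooth one, by \eqref{eq:conj}. We will divide $f$ by small products of commutators until it is tangent to the identity along $\partial\HH$. Fix a smooth compactly supported function $\chi(y)$, with values in $[0,1]$, that equals $1$ near $0$.

(a) \emph{The boundary values.} By Proposition \ref{prop:ball}, the restriction of $f$ to $\partial\HH$ is a product of four commutators with small entries. Each entry $g$ has the small extension $(x,y)\mapsto(x+\chi(y)(g(x)-x),y)$. Dividing by the corresponding product of commutators, we may assume that $f$ is the identity on $\partial\HH$. Then
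\[
Df(x,0)=\begin{pmatrix}I&v(x)\\0&e^{u(x)}\end{pmatrix},
\]
where $v$ and $u$ are continuous, uniformly small, and supported in a fixed ball $B\subset\R^m$. Call $(v,u)$ the \emph{data} of $f$. The data of maps fixing $\partial\HH$ pointwise multiply by the rule
\[
(v_1,u_1)(v_2,u_2)=(v_2+e^{u_2}v_1,\,u_1+u_2).
\]

(b) \emph{Realizing data.} Let $\rho$ be a smooth compactly supported probability density on $\R^m$, and write $\phi_y(x):=y^{-m}\phi(x/y)$ for any function $\phi$. Given $(v,u)$ as above, put $z:=(v,e^u-1)$ and
\[
E_{v,u}(x,y):=(x,y)+\chi(y)\,y\,(\rho_y*z)(x),\qquad E_{v,u}(x,0):=(x,0).
\]
The $x$-derivative of $y\,(\rho_y*z)$ is $(\nabla\rho)_y*z$. Its $y$-derivative is $\rho_y*z-(\operatorname{div}(x\rho))_y*z$. The functions $\nabla\rho$ and $\operatorname{div}(x\rho)$ have integral zero, so these derivatives tend uniformly to $0$ and to $z$ as $y\to0$. They are also bounded by a constant times $\sup|z|$. Thus $E_{v,u}$ is a small $C^1$ diffeomorphism of $\HH$ with data $(v,u)$.

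(c) \emph{Removing $u$.} Since $m\geq1$, there are smooth compactly supported vector fields $X_\pm$ on $\R^m$ whose time-one maps $\beta_\pm$ send $B$ into two disjoint balls contained in $B$. On continuous functions supported in $B$, with the supremum norm, the operator
\[
T\phi:=\tfrac12\big(\phi\circ\beta_+^{-1}+\phi\circ\beta_-^{-1}\big)
\]
has norm at most $1/2$. Put $w:=\frac12\sum_{k\geq0}T^ku$. Then $\sup|w|\leq\sup|u|$ and
\[
u=(w-w\circ\beta_+^{-1})+(w-w\circ\beta_-^{-1}).
\]
Let $\hat\beta_\pm$ be the time-one map of $\chi(y)X_\pm(x)$. The small map $[E_{0,w},\hat\beta_+][E_{0,w},\hat\beta_-]$ fixes $\partial\HH$ pointwise and has data $(0,u)$. Dividing by it, we may assume that $f$ has data of the form $(v,0)$, with $v$ still supported in $B$.

(d) \emph{Removing $v$.} Let $\zeta(x)$ be a smooth compactly supported function equal to $\log2$ on $B$. The time-one map $\Delta$ of $\zeta(x)\chi(y)\,y\,\partial_y$ has data $(0,\zeta)$. By the multiplication rule, the small map $[E_{2v,0},\Delta]$ has data $(2v-2e^{-\zeta}v,0)=(v,0)$. Dividing by it, we may assume that $f$ is tangent to the identity along $\partial\HH$.

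Now extend $f$ by the identity to $\R^{m+1}$, and apply Theorem \ref{thm:main} (i) with $K=\{y\leq0\}$. The entries preserve $\HH$ and, for $\|f\|$ small enough, have size less than $1$. They therefore lie in $\Diff^1_c(\HH)_0$.
\end{proof}

\section{Compact operators}
Our results have a parallel in operator theory, which is not used in the proofs. A germ in $P_n$ determines a null sequence, namely the suprema of $|Df-I|$ over dyadic annuli, much as a compact operator determines its singular values. \cite{pt71} showed that every compact operator on an infinite-dimensional Hilbert space is a finite sum of commutators of compact operators. For $p>1$, they also showed that an operator in the Schatten class of exponent $p$ is a finite sum of commutators with entries in the class of exponent $2p$. These two statements correspond to parts (ii) and (i) of Theorem \ref{thm:main}. Smaller ideals can carry singular traces, and the homomorphism $\Psi$ in the proof of Proposition \ref{prop:moduli} is modeled on the trace of \cite{dixmier66}.

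\end{document}
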